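\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.1em,itemsep=3pt,topsep=5pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathcal E}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\TT}{\mathcal T}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\dvg}{div}
\title{A Perimeter-Minimizing Foam Other Than the Honeycomb}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
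\maketitle

\begin{abstract}
We study partitions of the plane into regions of unit area whose perimeter cannot be reduced by any compactly supported change that preserves the areas. Heppes and Morgan conjectured in 2004 that the regular hexagonal honeycomb is the only such partition. We disprove this conjecture. In fact, there is a minimizer whose regions are topological disks of bounded diameter, one with at most five sides and one with at least seven. It minimizes even against competitors with any number of regions of area at most one. Conversely, a minimizer with connected regions of bounded diameter is the honeycomb if either kind of defect is absent. We first minimize on a large flat cone surface, with an upper bound on the areas. A signature count for the second variation shows that, in a suitable minimizer, all but two cells attain the bound. Boundedness of the pressure and recurrence of the network of cells then force a defect far from these two cells and from the cone points. The counterexample is a limit centered at this defect.
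\end{abstract}

\section{Introduction}\label{sec:introduction}
How to divide the plane into equal areas with the least boundary is a question that goes back to antiquity. L.~Fejes T\'oth~\cite{ft} proved that the regular hexagonal honeycomb is best among divisions into convex regions, and Hales~\cite{hales} removed the convexity assumption. Since the total length is infinite, the question has several formulations; see Morgan~\cite{morgan1999}. The average length per unit area does not detect bounded changes, so it cannot single out the honeycomb. A formulation that does detect them asks for every bounded portion to be optimal.

A \emph{partition} is a countable family $\EE=(E_j)$ of measurable sets, called \emph{regions}, that are disjoint and cover the plane up to null sets, and whose perimeter
\[
P(\EE;B)=\frac12\sum_jP(E_j;B)
\]
is finite in every open disk $B$. Here $P(E;B)$ is the usual relative perimeter~\cite{maggi}. Regions need not be connected. A \emph{unit partition} is one in which every region has area $1$. It is \emph{minimizing} if
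\begin{equation}\label{eq:minimizing}
P(\EE;B)\le P(\EE';B)
\end{equation}
for every open disk $B$ and every unit partition $\EE'$ that agrees with $\EE$, region by region, outside a compact subset of $B$.

By Hales's theorem, the honeycomb is minimizing. Heppes and Morgan~\cite[Conjecture~3.1]{hm} conjectured a classification of minimizing infinite clusters of equal areas, according to which a minimizer that fills the plane must be the honeycomb. This paper shows that this assertion is false, and gives a condition on the numbers of sides under which it is true.

Heppes and Morgan proved uniqueness among doubly periodic minimizers with connected regions~\cite[Proposition~3.3]{hm}. They also recorded a candidate counterexample, a honeycomb with one pentagon--heptagon dislocation, together with Weaire's observation that a topological obstruction prevents its removal~\cite[Remark~3.2]{hm}. Such an obstruction does not by itself produce a minimizer, and they noted that there is no general existence theory for infinite clusters. The main difficulty is that regions may be disconnected. Along a sequence of approximating problems, part of a region near the defect could move off to infinity, leaving a limit with unequal areas.

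Quantitative forms of Hales's theorem were proved by Caroccia and Maggi~\cite{cm} on tori and by Caroccia, DeMason, and Maggi~\cite{cdm} for large finite clusters. For partitions with finitely many regions, some of infinite area, uniqueness of minimizers under compact changes is known in several planar cases~\cite{abv,npt}, while nonstandard minimizers have been found in high dimensions~\cite{bnns,npt2}. Dislocations have been constructed as minimizers in a scalar lattice model by Hudson and Ortner~\cite{ho}. None of these results gives a second minimizing unit partition of the plane.

\subsection{Main results}
\begin{theorem}\label{thm:main}
There is a minimizing unit partition of the plane that is not congruent to the regular hexagonal honeycomb.
\end{theorem}

The example has further properties. Call a unit partition \emph{strongly minimizing} if \eqref{eq:minimizing} also holds when the regions of $\EE'$ are only required to have area at most $1$, and new regions may be created inside the compact set. Call a minimizing partition \emph{normal} if its regions are connected and have uniformly bounded diameters. Its interfaces are then circular arcs and segments that meet in threes; see Section~\ref{sec:definitions}. The number of \emph{sides} of a region is the number of triple points on its boundary.

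\begin{theorem}\label{thm:structure}
There is a normal, strongly minimizing unit partition of the plane that has a region with at most five sides and a region with at least seven sides. All its regions are topological disks.
\end{theorem}

Neither kind of defect can be avoided.

\begin{theorem}\label{thm:rigidity}
Let $\EE$ be a normal minimizing unit partition of the plane.
\begin{enumerate}
\item If every region has at least six sides, or if every region has at most six sides, then $\EE$ is congruent to the honeycomb.
\item If only finitely many regions have a number of sides $n\ne6$, then the sum of $n-6$ over all regions is zero.
\end{enumerate}
\end{theorem}

The example is obtained by compactness. We do not determine whether it is the single dislocation proposed in~\cite{hm}. The proofs use neither computation nor Hales's inequality.

\subsection{Method of proof}
We minimize perimeter on a large flat surface with three cone points, among partitions into regions of area \emph{at most} $1$. This relaxation is close to the truncation of areas used by Hales~\cite{hales}. Each connected component is now admissible by itself, so nothing is lost at infinity. The price is that components of area less than $1$ may appear.

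The main step shows that a suitable minimizer has at most two such components, however large the surface is. They have the highest pressure. This allows the second variation to be written as a nonnegative combination of one quadratic form for each cell. We bound the signature of each form, and Euler's formula turns these bounds into the number two. Second variation was used to limit the components of highest pressure by Ca\~nete and Ritor\'e~\cite{cr}, with a bound depending on the number of regions. Our forms extend the area form on polygons with prescribed edge directions, whose signature was computed by Bavard and Ghys~\cite{bg}.

The defect is produced by the pressure, whose weighted Laplacian at a disk-shaped cell with $n$ sides is $(n-6)\pi/3$. This identity is familiar in the physics of foams; see Graner, Jiang, Janiaud, and Flament~\cite{gjjf}. We prove that the pressure is bounded and then use recurrence. For disk packings, this way of deriving rigidity from a bound on the degrees goes back to B\'ar\'any, F\"uredi, and Pach~\cite{bfp}. We use it in the form given by Zhang~\cite[Lemmas~6.1 and~6.2]{zhang}, where logarithmic radii satisfy an exact equation of the same kind. A cone point of angle $\pi/2$ carries a charge that is not a multiple of $\pi/3$, and this forces defects at arbitrarily large distances from it.

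Section~\ref{sec:definitions} recalls the regularity theory and the pressure equation. Section~\ref{sec:local} gives uniform estimates on the cone surface, and Section~\ref{sec:saturation} bounds the number of small cells. Section~\ref{sec:pressure} bounds the pressure. Section~\ref{sec:global} applies recurrence and passes to the plane.

\section{Definitions and the pressure equation}\label{sec:definitions}
We write $|E|$ for area and $B_r(x)$ for an open metric ball. The letters $K$ and $c$ denote positive constants that may change from line to line. For a normal partition of the plane they may depend on its diameter bound $D$. Otherwise they are absolute.

\begin{proposition}[Planar regularity]\label{prop:regularity}
Let a connected open subset $\Omega$ of a flat surface be partitioned into finitely many regions of positive area. Suppose that no compactly supported change preserving all areas reduces the perimeter. Then, after changes on null sets, the interfaces form a relatively closed set $\Gamma$ that is a locally finite union of circular arcs and segments meeting in threes at angles $2\pi/3$. Each arc separates two different regions. There are numbers $p_j$, called pressures, such that an arc between $E_i$ and $E_j$ has curvature $p_i-p_j$, counted positive when it bulges out of $E_i$.
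\end{proposition}
See Morgan~\cite{morgan1994} and Maggi~\cite[Chapters~29--30]{maggi}. These references treat finite clusters, but the arguments are local; see also~\cite{clm,npt}.

A \emph{cell} is a component of the complement of $\Gamma$. Two cells whose closures meet share an arc, and so belong to different regions. The boundary of a bounded cell is a disjoint union of simple closed curves, which turn left by $\pi/3$ at each triple point when the cell is kept on the left. In the partitions that we study, the cells themselves will be the regions. Thus each cell $C$ has a pressure $p(C)$, and for a compactly supported displacement of $\Gamma$ the first variations of perimeter and area satisfy
\begin{equation}\label{eq:first-variation}
\delta P=\sum_Cp(C)\,\delta|C|.
\end{equation}

Let $n(C)$ be the number of sides of $C$ and $\chi(C)$ its Euler characteristic. We call $C$ \emph{hexagonal} if $\chi(C)=1$ and $n(C)=6$. Let $\ell(C,C')$ be the length of the common boundary of two different cells, and put
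\[
\Delta f(C)=\sum_{C'}\ell(C,C')\bigl(f(C')-f(C)\bigr).
\]
The integral of the curvature along $\partial C$ is $-\Delta p(C)$. The Gauss--Bonnet formula therefore gives
\begin{equation}\label{eq:charge}
\Delta p(C)=\frac\pi3\bigl(n(C)-6\chi(C)\bigr)+\omega(C),
\end{equation}
where $\omega(C)$ is the total angle deficit of the cone points in $C$. In the plane $\omega=0$.

\begin{lemma}\label{lem:normal}
In a normal minimizing unit partition of the plane, $P(\EE;B_1(x))\le K$ for all $x$, and every cell is a topological disk.
\end{lemma}
\begin{proof}
At most $\pi(R+D)^2$ regions meet a disk of radius $R$, so Proposition~\ref{prop:regularity} applies in every disk. Replacing the contents of $B_1(x)$ by parallel slices of the same areas gives the length bound.

If a cell has a hole, translate the hole and its contents until it first touches another boundary curve of the cell. Areas are preserved and the perimeter does not increase, so the new partition is minimizing. Contact along an arc would shorten it. An isolated contact gives a point where at least four arcs meet. Both are impossible.
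\end{proof}

\section{Local restrictions on a cone surface}\label{sec:local}
For $L\ge100$, let $\Sigma_L$ be the quotient of $\R^2$ by the group generated by the translations in $L\Z^2$ and the rotation through $\pi/2$ about the origin. It is a topological sphere, flat except at three cone points of angles $\pi/2$, $\pi/2$, and $\pi$. Let $o$ be the image of the origin. The ball of radius $L/3$ about each cone point is a ball in a flat cone. Every ball $B_r(x)$ is the image of a planar disk of radius $r$, and for $r\le1$ the projection is at most four-to-one on that disk.

A partition of $\Sigma_L$ is \emph{admissible} if all its regions have area at most $1$. It is \emph{optimal} if it has the least perimeter among admissible partitions. The first lemma repairs small violations of the area bound.

\begin{lemma}[Trimming]\label{lem:trimming}
Let $0<a\le1/2$. A set $E\subset\Sigma_L$ of finite perimeter with $1<|E|\le1+a$ can be divided into two sets of area at most $1$ by adding interfaces of length at most $32\sqrt a$.
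\end{lemma}
\begin{proof}
Identify $E$ with its set of density points. Choose $s\in[\sqrt a/2,\sqrt a]$ with $L/s\in\Z$. The grid of lines on which one coordinate belongs to $\pm t+s\Z$ descends to $\Sigma_L$. Its length in $E$ has average $4|E|/s$ over $t\in(0,s)$; fix $t$ for which it is no larger. The grid cuts $E$ into pieces of area at most $a$. The lengths of the cuts bordering the individual pieces sum to at most $8|E|/s$. Take pieces in increasing order of the ratio of cut length to area, until their total area first reaches $a$. Their union has area in $[a,2a]$ and is cut off by length at most $16a/s\le32\sqrt a$.
\end{proof}

\begin{lemma}\label{lem:existence}
Optimal partitions exist. The interfaces of each form a finite graph $\Gamma$ as in Proposition~\ref{prop:regularity}, and $\Gamma$ avoids the cone points.
\end{lemma}
\begin{proof}
Merging regions does not increase perimeter. Given an admissible partition, merge all but finitely many regions into one of area at most $1$. Then merge pairs as long as admissibility allows. At most $2|\Sigma_L|+1$ regions remain. Existence follows from compactness and lower semicontinuity for sets of finite perimeter.

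For an optimal partition, merging cannot remove any interface. We may thus suppose that there are finitely many regions, and apply Proposition~\ref{prop:regularity} away from the cone points. Write $B_r$ for the ball about a fixed cone point. Small changes of the areas can be undone at linear cost by pushing arcs that lie away from this point. Hence there are $\Lambda,r_0>0$ such that, for $r<r_0$, reassigning a subset $F\subset B_r$ to an existing region lowers the perimeter by at most $\Lambda|F|$.

Suppose that arbitrarily small circles $\partial B_r$ miss $\Gamma$. Such a circle lies in one region $E$. Assigning $F=B_r\setminus E$ to $E$ saves at least $c\sqrt{|F|}$, by the isoperimetric inequality. For small $r$ this forces $|F|=0$, so $\Gamma$ misses a neighborhood of the cone point.

Otherwise we may assume that every circle with $r<r_0$ meets $\Gamma$, and that $\pi\Lambda r_0<2-\pi/2$. All but countably many of these circles cross $\Gamma$ transversally and away from triple points, and then they cross it at least twice. Let $k\ge2$ be the least number of crossings, attained at radius $r$. The length of $\Gamma$ in $B_r$ is at least $kr$. Assign $B_r$ to the region containing the longest of the $k$ arcs of $\partial B_r$. Since the cone angle is at most $\pi$, we obtain
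\[
kr\le\pi r(1-1/k)+\Lambda\pi r^2.
\]
This is impossible, because $k-\pi(1-1/k)\ge2-\pi/2$ for $k\ge2$. Thus $\Gamma$ is a compact subset of the flat part, and so is a finite graph.
\end{proof}

Splitting the regions of an optimal partition into their cells preserves optimality. We assume from now on that this has been done.

\begin{lemma}[Uniform estimates]\label{lem:density}
There are absolute constants $c,D,K$ such that the following statements hold for every optimal partition $\EE$ of $\Sigma_L$.
\begin{enumerate}
\item $P(\EE;B_r(x))\le2\pi r$ for $r\le1/2$.
\item If $x$ lies in a cell $C$, $r\le1/4$, and $C\not\subset B_{2r}(x)$, then $|C\cap B_{2r}(x)|\ge cr^2$.
\item Every cell has diameter at most $D$ and perimeter at most $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), make $B_r(x)$ a new region.

For (ii), put $a=|C\cap B_{2r}(x)|$ and suppose that $a\le r^2/8$. Lift $x$ to $\tilde x\in\R^2$, and let $\tilde C$ be the component of the preimage of $C$ that contains $\tilde x$. It meets every circle about $\tilde x$ of radius $t<r$. Its area in $B_r(\tilde x)$ is at most $4a$, so the radii $t<r$ for which it contains the whole circle have measure at most $r/2$. The remaining circles meet $\partial\tilde C$. After projection, $P(C;B_r(x))\ge r/8$.

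By (i) and the coarea formula, there is $t\in(r,2r)$ such that $C\cap\partial B_t(x)$ has length at most $3a/r$ and the circle $\partial B_t(\tilde x)$ meets the preimage of $\Gamma$ in at most $48\pi$ points. Thus boundedly many cells meet $\partial B_t(x)$. The cells contained in $B_t(x)$ have total area less than $1$, and we merge them into one region. Now at most $N$ regions meet $B_t(x)$, where $N$ is absolute. One of them shares length at least $r/(8N)$ with $C$ inside this ball. Transfer $C\cap B_t(x)$ to that region and apply Lemma~\ref{lem:trimming} if necessary. Optimality gives
\[
\frac r{8N}\le\frac{3a}r+32\sqrt a,
\]
and therefore $a\ge cr^2$.

A cell of diameter $d\ge2$ is connected, so it contains at least $d/2$ points at mutual distances at least $1$. Applying (ii) at these points with $r=1/4$ bounds $d$. The perimeter bound follows from (i).
\end{proof}

\begin{lemma}[Limits of cells]\label{lem:limits}
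Let $C_k$ be cells of optimal partitions, lying in a fixed $\Sigma_L$ or identified isometrically with subsets of a fixed planar disk. Suppose that they converge in $L^1$ to a region $E$, of positive area, of a partition whose interfaces are as in Proposition~\ref{prop:regularity}. Then $E$ is a single cell, and $\overline{C_k}\to\overline E$ in Hausdorff distance.
\end{lemma}
\begin{proof}
Let $Z$ be a subsequential Hausdorff limit of the sets $\overline{C_k}$. It is connected and contains $\overline E$. The areas $|C_k|$ are bounded below, so Lemma~\ref{lem:density}(ii) applies for all small $r$, uniformly in $k$. Hence $E$ has positive area in every neighborhood of each point of $Z$, and $Z=\overline E$. The finitely many cells of $E$ have disjoint closures, so there is only one.
\end{proof}

We need one further choice among the optimal partitions. Put $S(\EE)=\sum_C\sqrt{|C|}$, the sum being over the cells.

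\begin{lemma}\label{lem:selection}
Among the optimal partitions of $\Sigma_L$, there is one that minimizes $S$.
\end{lemma}
\begin{proof}
Take a minimizing sequence for $S$, and list the cells of each term in decreasing order of area. The $j$th cell has area at most $S^2/j^2$. A subsequence therefore converges, cell by cell in $L^1$, to an admissible partition $(E_j)$ of the whole surface. It is optimal by lower semicontinuity. By Lemmas~\ref{lem:existence} and~\ref{lem:limits}, its nonnull regions are its cells. Fatou's lemma shows that it minimizes $S$.
\end{proof}

From now on $L\ge100(D+1)$, and $\EE_L$ denotes a partition given by Lemma~\ref{lem:selection}.

\section{Excluding three unsaturated cells}\label{sec:saturation}
A cell is \emph{saturated} if its area is $1$, and \emph{unsaturated} otherwise.

\begin{theorem}\label{thm:saturation}
The partition $\EE_L$ has at most two unsaturated cells.
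\end{theorem}

We will use two consequences of the diameter bound. First, the closure of each cell lies either in a Euclidean disk or in a cone ball. The former holds if the cell has a point at distance greater than $2D$ from all cone points, and the latter holds otherwise. Thus a cell has one outer boundary curve and $1-\chi(C)$ inner ones.

Second, orient these curves with the cell on the left. The total turning $T$ of the outer curve, including its corners, is $2\pi$ if it encloses no cone point, and is the cone angle otherwise. Each inner curve has $T<0$. In particular, no boundary curve is a closed geodesic.

\subsection{The quadratic form of a cell}
Insert vertices of degree two in the curved arcs of $\Gamma$, including any closed circles, so that every edge turns through an angle less than $\pi$. Let $v$ be the total number of vertices, and let $e_c$ and $e_s$ be the numbers of curved and straight edges. Euler's formula reads
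\begin{equation}\label{eq:euler}
v-e_c-e_s+\sum_C\chi(C)=2.
\end{equation}
Along $\partial C$, write $\tau$ for the unit tangent, $\nu$ for the outward normal, and $\kappa$ for the curvature. With primes denoting derivatives in arc length, $\tau'=-\kappa\nu$ and $\nu'=\kappa\tau$. An edge is \emph{convex} for $C$ if $\kappa>0$ and \emph{concave} if $\kappa<0$. Let $m(C)$ be the number of concave edges of $C$. Each curved edge is concave for exactly one of its two cells, so
\begin{equation}\label{eq:concave}
\sum_Cm(C)=e_c.
\end{equation}

Let $\VV$ be the space of normal displacements $h\nu$ of the edges that satisfy the following conditions.
\begin{enumerate}
\item On a straight edge, $h$ is constant.
\item On a curved edge, $h=\rho+z\cdot\nu$ for a constant $\rho$ and a constant vector $z$.
\item At each vertex there is one vector whose normal components along the incident edges are the values of $h$.
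\end{enumerate}
We denote an element simply by $h$, with the sign determined by the cell under consideration. Condition (iii) is one linear equation at each vertex, whether its degree is two or three. Hence
\begin{equation}\label{eq:dimension}
\dim\VV\ge3e_c+e_s-v.
\end{equation}
Define $\VV_C$ in the same way, using only the edges of $\partial C$. Restriction maps $\VV$ to $\VV_C$.

By (iii), every $h$ is the normal component of a continuous field $\xi=h\nu+w\tau$ that is smooth on each edge. With $\times$ denoting the determinant of two vectors, define
\begin{equation}\label{eq:form}
A_C(h)=\int_{\partial C}h\,ds,\qquad
Q_C(h)=\int_{\partial C}\xi\times\xi'\,ds
-\sum_{\substack{e\subset\partial C\\ \kappa\ne0}}\frac1\kappa\int_e(\xi'\cdot\nu)^2\,ds.
\end{equation}
Since $\xi'=(h'-\kappa w)\nu+(w'+\kappa h)\tau$, expansion gives
\begin{equation}\label{eq:form-normal}
Q_C(h)=\sum_{\substack{e\subset\partial C\\ \kappa\ne0}}\int_e\Bigl(\kappa h^2-\frac{h'^2}\kappa\Bigr)ds
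+\sum_{e\subset\partial C}[hw]_e,
\end{equation}
where $[\,\cdot\,]_e$ is the terminal value minus the initial value. The endpoint terms cancel at a vertex of degree two. At a corner, $\xi$ is determined by $h$. Thus $Q_C$ depends only on $h$. The contribution of an edge to \eqref{eq:form} changes sign with its orientation, so
\begin{equation}\label{eq:sum-zero}
\sum_CA_C(h)=0,\qquad\sum_CQ_C(h)=0\qquad(h\in\VV).
\end{equation}

\subsection{The signature bound}
If the outer curve of $C$ encloses no cone point, let $\TT_C\subset\VV_C$ be the two-dimensional space of normal components of constant vector fields on the enclosed disk. Otherwise put $\TT_C=\{0\}$.

\begin{lemma}\label{lem:signature}
For every cell $C$ there is a subspace $\WW_C\subset\VV_C$, of codimension at most $2m(C)+\chi(C)-1$, such that
\begin{equation}\label{eq:minkowski}
Q_C(h)\le\frac{A_C(h)^2}{2|C|}\qquad(h\in\WW_C).
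\end{equation}
Moreover, if $h\in\WW_C$ and $A_C(h)=Q_C(h)=0$, then $h\in\TT_C$.
\end{lemma}
\begin{proof}
First impose $\rho=0$ on each concave edge. These are $m(C)$ linear conditions. Fix one boundary curve, with total turning $T$ and with $m$ concave edges. We express its contribution to \eqref{eq:form-normal} as an integral over the angle $\varphi$ of the normal. A dot denotes $d/d\varphi$.

On a convex edge, regard $h$ as a function $H(\varphi)$. Since $d\varphi=\kappa\,ds$, the integral in \eqref{eq:form-normal} is $\int(H^2-\dot H^2)\,d\varphi$.

At a corner with displacement $\xi$, put $H(\varphi)=\xi\cdot\nu(\varphi)$ on the interval of length $\pi/3$ between the two normals. Then $\dot H=\xi\cdot\tau(\varphi)$ and $H^2-\dot H^2=-\frac d{d\varphi}(H\dot H)$. The integral over this interval is therefore the sum of the two endpoint terms at the corner.

On a concave edge the normal angle runs from $\varphi_0$ down to $\varphi_0-\theta$, where $0<\theta<\pi$, and $H(\varphi)=z\cdot\nu(\varphi)$. For such a function, $H^2-\dot H^2$ has integral zero over every interval of length $\pi$. Consequently
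\[
\int_{\varphi_0}^{\varphi_0-\theta}(H^2-\dot H^2)\,d\varphi
=\int_{\varphi_0}^{\varphi_0+\pi-\theta}(H^2-\dot H^2)\,d\varphi.
\]
We use the interval on the right, which has positive length. At its right end, $H$ is the negative of the terminal value of $h$.

Place all these intervals one after another, reversing the sign of $H$ after each concave edge. A straight edge needs no interval, because $h$ is constant on it. We obtain a continuous, piecewise smooth function on $[0,\Theta]$, where
\[
\Theta=T+m\pi>0,\qquad H(\Theta)=(-1)^mH(0).
\]
It depends linearly on $h$, and it vanishes only if $h$ vanishes on the curve. Expand it in the functions $e^{i\pi j\varphi/\Theta}$ with $j\equiv m\pmod2$. The contribution of the curve to $Q_C$ is
\[
\int_0^\Theta(H^2-\dot H^2)\,d\varphi
=\Theta\sum_{j\equiv m}\Bigl(1-\frac{\pi^2j^2}{\Theta^2}\Bigr)|\widehat H_j|^2.
\]
It becomes negative definite when we impose $\widehat H_j=0$ for $|j|\le m+T/\pi$. As $H$ is real, the number of real conditions is the number of these indices:
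\begin{center}
\begin{tabular}{@{}lll@{}}
\toprule
Boundary curve&Turning&Conditions\\
\midrule
Outer, enclosing no cone point&$T=2\pi$&$m+3$\\
Outer, enclosing a cone point&$0<T<2\pi$&$m+1$\\
Inner&$-2\pi\le T<0$&$m-1$\\
\bottomrule
\end{tabular}
\end{center}
Add these numbers over the boundary curves, and include the initial $m(C)$ conditions. We find a subspace $\mathcal N_0\subset\VV_C$ on which $Q_C$ is negative definite, of codimension at most
\[
2m(C)+\chi(C)+\dim\TT_C.
\]

Let $x$ be the position field in the Euclidean disk containing $C$, or the radial position field in the cone ball. Then $x'=\tau$, and $g=x\cdot\nu$ belongs to $\VV_C$. If a field $\zeta$ satisfies $\zeta'\cdot\nu=0$, polarization of \eqref{eq:form} and integration by parts give
\[
Q_C(\zeta\cdot\nu,h)=\int_{\partial C}\xi\times\zeta'\,ds.
\]
Thus $\TT_C$ lies in the kernel of the bilinear form, and
\[
Q_C(g,h)=A_C(h),\qquad Q_C(g)=A_C(g)=2|C|.
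\]
The projection $h\mapsto h-A_C(h)g/(2|C|)$ onto $\ker A_C$ lowers $Q_C$ by $A_C(h)^2/(2|C|)$. It therefore maps $\mathcal N_0$ injectively onto a negative definite subspace $\mathcal N\subset\ker A_C$. The space
\[
\WW_C=\mathcal N\oplus\TT_C\oplus\R g
\]
has the required codimension. Its three summands are orthogonal for $Q_C$, which gives both remaining assertions.
\end{proof}

\subsection{The second variation and the dimension count}
\begin{lemma}\label{lem:stability}
Suppose that $\EE_L$ has an unsaturated cell. Then $q(C)=\max p-p(C)$ vanishes on every unsaturated cell. If $h\in\VV$ satisfies $A_C(h)=0$ for every saturated cell $C$, then
\begin{equation}\label{eq:stability}
\sum_Cq(C)Q_C(h)\ge0.
\end{equation}
\end{lemma}
\begin{proof}
By pushing edges along a chain of adjacent cells, we can move a small area from any cell to an unsaturated cell and leave the other areas fixed. This is admissible. By \eqref{eq:first-variation}, an unsaturated cell therefore has the highest pressure.

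The functional $\mathcal L=P+\sum_Cq(C)|C|$ has zero first variation in every direction, since the total area is fixed. Let $\xi$ be a field on $\Gamma$ with normal component $h$. Under the displacement $t\xi$, the second derivative of the length of an edge is $\int_e(\xi'\cdot\nu)^2ds$, and that of $|C|$ is $\int_{\partial C}\xi\times\xi'\,ds$. On a straight edge, $\xi'\cdot\nu=0$. On a curved edge between $C$ and $C'$, with curvature $\kappa$ as seen from $C$, we have $q(C)-q(C')=-\kappa$. Comparison with \eqref{eq:form} shows that the second derivative of $\mathcal L$ is the left side of \eqref{eq:stability}.

The pushes just described change the saturated areas independently. By the implicit function theorem, adding such pushes of size $O(t^2)$ keeps all saturated areas equal to $1$. The resulting partitions are admissible for small $|t|$. The correction does not affect the second derivative of $\mathcal L$, and $\mathcal L-P$ is constant along the corrected path. Optimality gives \eqref{eq:stability}.
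\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:saturation}]
Suppose that there are $u\ge3$ unsaturated cells. Require that $h\in\VV$ restrict to an element of $\WW_C$ for every cell, and that $A_C(h)=0$ for every saturated cell. By Lemma~\ref{lem:signature} and \eqref{eq:concave}, these are at most $2e_c+\sum_C\chi(C)-u$ linear conditions. By \eqref{eq:dimension} and \eqref{eq:euler}, the solution space has dimension at least
\[
(3e_c+e_s-v)-\Bigl(2e_c+\sum_C\chi(C)-u\Bigr)=u-2>0.
\]
We reach a contradiction by showing that every solution $h$ is zero.

By \eqref{eq:minkowski}, $Q_C(h)\le0$ for every saturated cell. Lemma~\ref{lem:stability} then gives $Q_C(h)=0$ whenever $q(C)>0$. On the boundary of each such cell, $h$ belongs to $\TT_C$. Every curved arc borders such a cell, since the pressures on its two sides differ. We may therefore choose $\xi$ to be constant along each curved arc and affine along each straight edge. These choices agree at the triple points, where $\xi$ is determined by any two of its normal components.

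For this field, $\xi'\cdot\nu=0$ everywhere. Displace $\Gamma$ by $t\xi$, with no correction. For small $|t|$ the perimeter is an affine function of $t$. Its slope is $-\sum_Cq(C)A_C(h)=0$. The areas are exactly
\[
|C_t|=|C|+tA_C(h)+\frac{t^2}2Q_C(h),
\]
and they remain at most $1$. The displaced partitions are thus optimal. Since $\EE_L$ minimizes $S$ among optimal partitions,
\[
0\le\frac{d^2}{dt^2}\Big|_{t=0}\sum_C\sqrt{|C_t|}
=\sum_C\frac1{2\sqrt{|C|}}\Bigl(Q_C(h)-\frac{A_C(h)^2}{2|C|}\Bigr).
\]
Hence equality holds in \eqref{eq:minkowski} for every cell. In particular, all $Q_C(h)$ are nonnegative. By \eqref{eq:sum-zero} they all vanish, and then so do all $A_C(h)$. Thus $h$ restricts to an element of $\TT_C$ for every cell $C$.

It follows that $h=0$ on the boundary of the cell containing $o$. Suppose that $h=0$ on $\partial C$, and let $h=z\cdot\nu$ on the boundary of an adjacent cell. If the two cells share a curved edge, then $z=0$. If they share a straight edge, the displacement at its endpoints is both $0$ and $z$. Since the adjacency graph is connected, $h=0$.
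\end{proof}

\section{The pressure bound}\label{sec:pressure}
The following estimate does not depend on the distance between the two cells. It comes from moving a whole unit of area from one to the other, and so uses minimality as well as equilibrium.

\begin{proposition}\label{prop:pressure}
One has $|p(C)-p(C')|\le K$ in each of the following cases:
\begin{enumerate}
\item $C$ and $C'$ are cells of a normal minimizing unit partition of the plane;
\item $C$ and $C'$ are saturated cells of $\EE_L$ contained in $B_{L/100}(o)$.
\end{enumerate}
\end{proposition}
\begin{proof}
In both cases the cells have bounded perimeter and boundedly many boundary curves. In (i) this is Lemma~\ref{lem:normal}. In (ii) it follows from Lemma~\ref{lem:density} and Theorem~\ref{thm:saturation}, because each hole contains a cell. The $\varepsilon$-neighborhood of the boundary of either cell thus has area at most $K\varepsilon$ for $\varepsilon\le1$. So there is a uniform $\varepsilon\in(0,1)$ such that $C$ and $C'$ contain balls of radius $\varepsilon$. Let $a,b\in\R^2$ be their centers, lifted to $B_{L/100}(0)$ in case (ii).

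Fix a smooth radial vector field $Y$ equal to $x/(2\pi|x|^2)$ for $|x|\ge\varepsilon/2$. Its divergence has integral $1$ and is supported in $B_\varepsilon(0)$. Put $R=4(|a|+|b|+1)$. For $|x|\ge R$, the field $Y(x-a)-Y(x-b)$ has the single-valued stream function
\[
\frac1{2\pi}\arg\frac{x-a}{x-b},
\]
written in complex notation. Its derivatives of order $k\le3$ are bounded by $K|x|^{-k}$. Cut off this function between radii $R$ and $2R$. This gives a smooth, compactly supported field $X$ with the same divergence as $Y(x-a)-Y(x-b)$. In case (ii), replace $X$ by the sum of its four rotated copies. The sum is supported in $B_{L/3}(0)$, and its flow descends to $\Sigma_L$. In either case,
\[
\int p\,\dvg X=p(C)-p(C'),\qquad
|\nabla^kX(x)|\le\frac K{(1+d(x))^{k+1}}\quad(k=0,1,2),
\]
where $d(x)$ is the distance from $x$ to the two centers.

Let $f(t)$ be the change in perimeter under the flow of $X$ for time $t$. By \eqref{eq:first-variation}, $f'(0)=p(C)-p(C')$. For $|t|\le1$, the flow moves points a bounded distance and has bounded differential. Differentiating the length element twice gives terms bounded by $K(|\nabla X|^2+|X||\nabla^2X|)$. The length of $\Gamma$ in unit balls is bounded, so
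\[
|f''(t)|\le K\int_\Gamma(1+d)^{-4}\,ds\le K.
\]

At time $t=\pm1$, only cells within a bounded distance of the two centers have changed area. Their images lie in two balls of bounded radius. In case (i), the number of these cells is bounded and equals the total area of their images. We divide the union of the images by vertical lines into the same number of regions of area $1$. In case (ii), we cover the images by boundedly many balls of radius $1/2$ and cut along their boundaries. Each operation produces a permitted competitor and adds length at most $K$. Hence
\[
0\le f(\pm1)+K\le\pm\bigl(p(C)-p(C')\bigr)+K.\qedhere
\]
\end{proof}

\section{Recurrence and passage to the whole plane}\label{sec:global}
\subsection{Recurrence and the total charge}
Consider either a normal minimizing unit partition of the plane or the partition $\EE_L$. Write $|x|$ for the distance from the origin or from $o$. Let $r\ge10(D+1)$ and $M\ge10$; on $\Sigma_L$, assume also that $2Mr<L/100$. For a finitely supported function on the cells, put
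\[
\DD(f)=\sum_{\{C,C'\}}\ell(C,C')\bigl(f(C)-f(C')\bigr)^2.
\]
Choose a point $x_C$ in each cell, and let $\psi(C)$ be $\log(Mr/|x_C|)/\log M$, truncated to $[0,1]$. The interfaces in a dyadic annulus of radius $t$ have length at most $Kt^2$, and $\psi$ changes across them by at most $K/(t\log M)$. At most $K\log M$ such annuli contribute. Therefore
\begin{equation}\label{eq:capacity}
\DD(\psi)\le\frac K{\log M}.
\end{equation}

\begin{lemma}\label{lem:recurrence}
\leavevmode
\begin{enumerate}
\item In the plane, a bounded function $f$ on the cells is constant if $\Delta f\ge0$ everywhere or $\Delta f\le0$ everywhere.
\item In either setting, suppose that every cell meeting $\{r\le|x|\le Mr\}$ is hexagonal, and that every cell contained in $\{r/2\le|x|\le2Mr\}$ has area $1$. Then
\[
\Bigl|\sum_{C\subset\{|x|<r\}}\Delta p(C)\Bigr|\le\frac K{\log M}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
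By \eqref{eq:capacity} and Dirichlet's principle, the network of cells with conductances $\ell$ is recurrent. Bounded superharmonic functions on a connected recurrent network are constant; see~\cite[Chapter~2]{lp}. This proves (i).

For (ii), let $U$ be the set of cells contained in $\{|x|<r\}$, and let $W$ be the set of cells contained in $\{|x|>Mr\}$. Let $\phi$ minimize $\DD$ subject to $\phi=1$ on $U$ and $\phi=0$ on $W$. Then $\DD(\phi)\le\DD(\psi)$. Moreover, $\Delta\phi$ is nonpositive on $U$, nonnegative on $W$, and zero elsewhere, with
\[
\sum_W\Delta\phi=-\sum_U\Delta\phi=\DD(\phi).
\]
By \eqref{eq:charge}, $\Delta p=0$ outside $U\cup W$. Summation by parts gives
\[
\sum_U\Delta p=\sum\phi\,\Delta p=\sum p\,\Delta\phi.
\]
The cells on which $\Delta\phi\ne0$ are contained in $\{r/2\le|x|\le2Mr\}$. By Proposition~\ref{prop:pressure}, their pressures differ by at most $K$. The last sum is thus at most $K\DD(\phi)$ in absolute value.
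\end{proof}

\begin{proposition}[Forced defects]\label{prop:defect}
For every $R>0$ and all sufficiently large $L$, there is a point $y$ in a nonhexagonal cell of $\EE_L$ such that $B_R(y)$ is a Euclidean disk and meets only saturated cells.
\end{proposition}
\begin{proof}
Choose $M\ge\max\{2R,10(D+1)\}$ so large that the bound in Lemma~\ref{lem:recurrence}(ii) is less than $\pi/6$. Let $L\ge100M^{12}$. No cell meets two of the three annuli
\[
\{M^{4j}\le|x|\le M^{4j+3}\},\qquad j=0,1,2.
\]
By Theorem~\ref{thm:saturation}, one of them meets only saturated cells. For this $j$, put $r=M^{4j+1}$.

The angle deficit at $o$ is $3\pi/2$. By \eqref{eq:charge},
\[
\sum_{C\subset\{|x|<r\}}\Delta p(C)\in\frac{3\pi}2+\frac\pi3\Z=\frac\pi6+\frac\pi3\Z.
\]
The sum therefore has absolute value at least $\pi/6$. By Lemma~\ref{lem:recurrence}(ii), some nonhexagonal cell contains a point $y$ with $r\le|y|\le Mr$. The ball $B_{r/2}(y)$ lies in the chosen annulus. It is a Euclidean disk, because the four lifts of $y$ nearest the origin are at mutual distances at least $\sqrt2\,r$.
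\end{proof}

\subsection{The limit partition}
\begin{proposition}\label{prop:limit}
There is a normal, strongly minimizing unit partition of the plane that is not congruent to the honeycomb.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:defect} with $R=k\to\infty$. Call the resulting partitions $\EE^k$, and identify $B_k(y)$ with the planar disk $B_k=B_k(0)$. List the cells contained in this disk as $C^k_1,C^k_2,\ldots$, in increasing order of distance from the origin. Then $C^k_1$ is nonhexagonal.

These cells have area $1$, diameter at most $D$, and bounded perimeter. For fixed $j$, the sets $C_j^k$ stay in a bounded disk. For fixed $R$ and large $k$, only cells with $j\le\pi(R+D)^2$ meet $B_R$. Along a subsequence, each $C_j^k$ therefore converges in $L^1$ to a set $E_j$, and $\EE=(E_j)$ is a unit partition of the plane with diameters at most $D$.

To prove strong minimality, let $\EE'$ have regions of area at most $1$ and agree with $\EE$ outside a compact subset of $B_R$. By the coarea formula, there are $t\in(R,R+1)$ and a subsequence such that the part of $\partial B_t$ on which $\EE^k$ and $\EE$ disagree has length tending to zero. We also choose $t$ so that none of these partitions has perimeter on $\partial B_t$. Use $\EE'$ inside $B_t$ and $\EE^k$ on the rest of the surface. Only boundedly many regions of this partition can have area greater than $1$, and their excess tends to zero. Lemma~\ref{lem:trimming} makes the partition admissible at a cost tending to zero. Optimality and lower semicontinuity give
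\[
P(\EE;B_t)\le\liminf_kP(\EE^k;B_t)\le P(\EE';B_t).
\]
Thus $\EE$ is strongly minimizing. By Proposition~\ref{prop:regularity} and Lemma~\ref{lem:limits}, each $E_j$ is a cell and $\overline{C_j^k}\to\overline{E_j}$ in Hausdorff distance. In particular, $\EE$ is normal.

Suppose that $\EE$ is a honeycomb. Nonadjacent hexagons have disjoint closures, so the corresponding cells of $\EE^k$ are eventually nonadjacent. For two adjacent hexagons, a small disk about the midpoint of their common side eventually meets both corresponding cells and no others. These cells are then adjacent. Thus, on any fixed finite set of indices, the adjacency graph of $\EE^k$ eventually agrees with the triangular lattice. In particular, $C_1^k$ has six neighbors.

The triangular lattice remains connected when two vertices are deleted. For large $k$, it follows that no Jordan curve running only through $C_1^k$ and one of its neighbors can enclose a third cell. Such a curve would exist if $C_1^k$ had a hole, or if it shared two sides with the same neighbor. Hence $C_1^k$ is hexagonal, a contradiction.
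\end{proof}

\subsection{Identification at constant pressure}
The next proof uses recurrence a second time. Applying a Liouville theorem to second differences is a familiar device for the Monge--Amp\`ere equation; compare Caffarelli and Li~\cite{cl}.

\begin{lemma}\label{lem:identification}
A normal minimizing unit partition with constant pressure is congruent to the honeycomb.
\end{lemma}
\begin{proof}
All sides are straight. By Lemma~\ref{lem:normal} and \eqref{eq:charge}, each cell is a convex hexagon with angles $2\pi/3$. All cells have the same six outward normals $\nu_i$, indexed cyclically by $i\in\Z/6\Z$. Let $\sigma_iC$ be the neighbor of $C$ across the side with normal $\nu_i$. The three cells at a vertex give
\[
\sigma_{i+3}=\sigma_i^{-1},\qquad\sigma_i\sigma_{i+2}=\sigma_{i+2}\sigma_i=\sigma_{i+1}.
\]
Thus the maps $\sigma_i$ commute.

Let $h_i(C)$ be the value of $x\cdot\nu_i$ on the $i$th side of $C$. It changes sign when that side is crossed in the opposite direction. The sum for the three crossings around a vertex is zero, because the three normals sum to zero. Since the plane is simply connected, there is a function $F$ on the cells with $h_i(C)=F(\sigma_iC)-F(C)$. The mixed area of two cells is
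\[
V(C,C')=\frac12\sum_i\ell(C,\sigma_iC)\,h_i(C').
\]
Therefore $\Delta F=2$ and $\Delta(F\circ\sigma_j)(C)=2V(C,\sigma_jC)$.

The width of a cell in direction $\nu_j$ is the bounded function
\[
w_j=h_j+h_{j+3}=F\circ\sigma_j+F\circ\sigma_{j+3}-2F.
\]
Minkowski's inequality says that two convex bodies of area $1$ have mixed area at least $1$, with equality only if they are translates~\cite[Section~7.2]{schneider}. Hence
\[
\Delta w_j(C)=2V(C,\sigma_jC)+2V(C,\sigma_{j+3}C)-4\ge0.
\]
By Lemma~\ref{lem:recurrence}(i), $w_j$ is constant. Equality holds in every application of Minkowski's inequality, so all cells are translates of one hexagon.

Suppose that this hexagon is not regular. Its perimeter then exceeds that of the regular hexagon of area $1$. In the union of the cells meeting $B_R(0)$, place all the regular hexagons of a honeycomb that fit in $B_R(0)$. The remainder has integer area $O(R)$ and lies in an annulus of bounded width. Radial cuts of total length $O(R)$ divide it into regions of area $1$. This replacement saves a positive multiple of $R^2$, up to an error $O(R)$, contrary to minimality.
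\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
By Lemma~\ref{lem:normal} and \eqref{eq:charge}, $\Delta p=(n-6)\pi/3$. The pressure is bounded by Proposition~\ref{prop:pressure}. Under either hypothesis in (i), Lemma~\ref{lem:recurrence}(i) makes it constant, and Lemma~\ref{lem:identification} applies. For (ii), choose $r$ so that $B_r(0)$ contains all nonhexagonal cells, and let $M\to\infty$ in Lemma~\ref{lem:recurrence}(ii).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:structure}]
Take the partition of Proposition~\ref{prop:limit}. It is strongly minimizing, hence minimizing, and it is not congruent to the honeycomb. Its regions are disks by Lemma~\ref{lem:normal}. By Theorem~\ref{thm:rigidity}(i), one of them has at most five sides and another has at least seven.
\end{proof}

\section{Further questions}\label{sec:questions}
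Theorem~\ref{thm:main} settles the uniqueness assertion of Heppes and Morgan for clusters that fill the plane. Our argument does not count the defects in the limit. It could produce an isolated dislocation or an entire grain boundary.

\begin{problem}
Is there a minimizing unit partition with exactly one pentagon, exactly one heptagon, and no other nonhexagonal cell, as suggested in~\cite[Remark~3.2]{hm}?
\end{problem}

By Theorem~\ref{thm:rigidity}, two is the least possible number of defects in a normal example other than the honeycomb. Grain boundaries with different angles suggest that there may be many more examples.

\begin{problem}
Are there uncountably many pairwise noncongruent minimizing unit partitions of the plane?
\end{problem}

Finally, normality is a conclusion in Theorem~\ref{thm:structure} but a hypothesis in Theorem~\ref{thm:rigidity}. We do not know whether every minimizing unit partition is normal, or whether every one is strongly minimizing.

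\end{document}
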